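\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Coro}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{expl}[thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\uu}{\mathcal{U}}
\newcommand{\kos}{/\!\!/}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\begin{abstract}
We prove that finite generation of mod $p$ cohomology passes to extensions and to quotients of arbitrary spaces. Let $F\to X\to B$ be a fibration with nilpotent monodromy whose fibre has finitely generated cohomology. Then the cohomology of $B$ is finitely generated if and only if that of $X$ is, and $H^*(F)$ is finite over $H^*(X)$. As a consequence, the base of any fibration whose fibre and total space are finite complexes has finitely generated mod $p$ cohomology. The case of a contractible total space is the finiteness theorem of Dwyer and Wilkerson for finite loop spaces.

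The proof rests on a Nullstellensatz for algebras over the cochains of an arbitrary space. We also show that finite partial groups have finitely generated cohomology, and that this persists in every fibration over a finite partial group whose fibre has the same property.
\end{abstract}

\title{A finiteness theorem for extensions of spaces and partial groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

An extension theory for the partial groups and localities of Chermak \cite{Ch} was developed by Gonz\'alez \cite{Go} and by Broto and Gonz\'alez \cite{BG}. There an extension is a fibre bundle, and the guiding question is which objects of $p$-local group theory are stable under this operation. Partial groups are stable. Saturation can be lost \cite{OV}, and \cite{Go} gives conditions under which it is kept. Two matters are left aside in \cite{Go}: the reverse passage from an extension to its quotient, and the homological algebra of partial groups.

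In this paper we settle the extension question and the quotient question for the basic finiteness property of the subject, namely finite generation of mod $p$ cohomology. This property was established for finite groups and compact Lie groups by Evens \cite{Ev} and Venkov \cite{Ve}, for Borel constructions by Quillen \cite{Qu}, for finite loop spaces by Dwyer and Wilkerson \cite{DW2}, for $p$-local finite groups in \cite{BLO}, and for $p$-local compact groups in \cite{BCHV}. Each of these proofs needs a supply of subgroups or representations. We show that it is enough to have a fibration. Cohomology is taken with coefficients in $\F_p$ unless we say otherwise.

\begin{Th}\label{ThmA}
Let $F\to X\to B$ be a fibration of connected spaces such that $\pi_1(B)$ acts nilpotently on each $H^i(F)$. Suppose that the algebra $H^*(F)$ is finitely generated. Then the following are equivalent.
\begin{enumerate}[(i)]
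\item The algebra $H^*(B)$ is finitely generated.
\item The algebra $H^*(X)$ is finitely generated, and $H^*(F)$ is a finitely generated module over it.
\end{enumerate}
\end{Th}

The condition on the module says, in the language of $p$-compact groups, that $F\to X$ is a monomorphism. It cannot be dropped, as the path fibration over $K(\Z/p,2)$ shows. The implication from (ii) to (i) is the harder one. It assumes nothing about the cohomology of $B$, and it is of interest even when the fibre and the total space are finite. In that case no hypothesis on the monodromy is needed.

\begin{Coro}\label{CorB}
Let $F\to X\to B$ be a fibration with $B$ connected. If $F$ is nonempty, and both $F$ and $X$ have the homotopy type of finite complexes, then $H^*(B;\F_p)$ is finitely generated for every prime $p$.
\end{Coro}

When $X$ is contractible this is the main theorem of \cite{DW2}. Our proof does not use maximal tori, and it needs no transfer to a torus normalizer. When $F$ is a sphere the statement follows from the Gysin sequence; such spaces $B$ are studied by Adem and Smith \cite{AS}. As far as we know the general case is new. It is a phenomenon of positive characteristic, since it fails with rational coefficients (Example \ref{rational}).

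These results come from a statement about the cochain algebra $C^*(B)$ of a completely arbitrary space. Given a module $T$ and classes $a_1,\dots,a_n$, let $T\kos(a_1,\dots,a_n)$ be the Koszul object obtained from $T$ by coning off each $a_i$.

\begin{Th}\label{ThmC}
Let $B$ be a connected space, and let $T$ be an algebra over $C^*(B)$ such that $T\otimes_{C^*(B)}\F_p=0$. Then there are finitely many classes $a_1,\dots,a_n\in H^*(B)$, of positive even degree, such that $T\kos(a_1,\dots,a_n)=0$.
\end{Th}

One may read this as a Nullstellensatz: the base point of $B$ is cut out by the cohomology classes of positive degree. It leads to the following criterion.

\begin{Coro}\label{CorD}
The cohomology of a connected space $B$ is finitely generated if and only if some nonzero perfect $C^*(B)$-module has finite-dimensional cohomology.
\end{Coro}

In particular, every cochain algebra which is proxy-regular in the sense of Dwyer, Greenlees and Iyengar \cite{DGI} has Noetherian cohomology. Finally we return to partial groups, which we regard as simplicial sets as in \cite{Go}.

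\begin{Th}\label{ThmE}
Let $\M$ be a finite partial group. Then the following holds.
\begin{enumerate}[(i)]
\item The algebra $H^*(\M)$ is finitely generated, and $H^*(\M;L)$ is a finitely generated module over it for each finite-dimensional local coefficient system $L$.
\item If $F\to X\to|\M|$ is a fibration, $F$ is connected and $H^*(F)$ is finitely generated, then $H^*(X)$ is finitely generated.
\end{enumerate}
\end{Th}

For instance, $\M$ may be any locality and $F$ the classifying space of any $p$-local compact group. The monodromy is arbitrary, and the extension need not be rigid, admissible or good in the sense of \cite{Go}.

\emph{Organization of the paper.} Section \ref{Sback} collects what we need about cochain algebras and unstable modules. Section \ref{SEM} treats Eilenberg--Mac Lane spaces. In Section \ref{Snull} we prove Theorem \ref{ThmC} and Corollary \ref{CorD}, and in Section \ref{Sext} we prove Theorem \ref{ThmA}. Section \ref{Spartial} is about partial groups. Section \ref{Sapp} contains the proof of Corollary \ref{CorB} and some examples.

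\emph{A note to the reader.} The proof of Theorem \ref{ThmC} is an induction along a Postnikov tower. It is modelled on the induction over central subgroups in \cite{Ev}, with the theory of Lannes and Schwartz in place of the norm map. The nilpotence argument in Proposition \ref{EMcase} adapts the vanishing line method of Devinatz, Hopkins and Smith \cite{DHS}. The regular sequence in Proposition \ref{loopmap} is of the kind used by Broto and Henn \cite{BH}. Lemma \ref{loopnil} is essentially an observation of Dwyer and Wilkerson \cite{DW1}.

\section{Background on cochain algebras}\label{Sback}

We write $k=\F_p$. All spaces have the homotopy type of CW complexes, and connected spaces are given a base point. For a connected space $B$, the cochains $R=C^*(B)$ form an augmented commutative (that is, $E_\infty$) algebra over $k$. Modules and tensor products are understood in the derived sense. An \emph{$R$-algebra} is an associative algebra in $R$-modules, so it is zero if and only if its unit is null.

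A module $M$ is \emph{finite-dimensional} if $H^*(M)$ is. We denote by $\thick(M)$ the smallest full subcategory which contains $M$ and is closed under shifts, cones and retracts. The \emph{perfect} modules are those in $\thick(R)$. Note that $\thick(M)$ is closed under tensoring with perfect modules.

\begin{defi}
A \emph{sequence} in $H^*(B)$ is a finite list $a=(a_1,\dots,a_n)$ of homogeneous classes of positive even degree. We write $k[a]$ for the subalgebra that they generate, and $R/a_i$ for the cone of multiplication by $a_i$. For an $R$-module $M$ we set
$$
M\kos a=M\otimes_R R/a_1\otimes_R\dots\otimes_R R/a_n .
$$
\end{defi}

The algebra $H^*(B)$ is finitely generated if and only if it is a finite module over $k[a]$ for some sequence $a$. This is also equivalent to $H^*(B)$ being Noetherian.

\begin{lmm}\label{koszul}
Let $M$ be an $R$-module, and let $a$ and $b$ be sequences.
\begin{enumerate}[(i)]
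\item If each $b_j$ has a power in the ideal generated by $a$, then $R\kos a\in\thick(R\kos b)$. In particular, $M\kos b=0$ implies $M\kos a=0$.
\item Suppose that $H^*(M)$ is bounded below. Then $M\kos a$ is finite-dimensional if and only if $H^*(M)$ is finite over $k[a]$, and $M\kos a=0$ only if $M=0$.
\end{enumerate}
\end{lmm}

\begin{proof}
The class $a_i^2$ acts as zero on $R/a_i$. In (i) it follows that each $b_j$ acts nilpotently on $R\kos a$. For large $e$, the module $R\kos a$ is then a retract of its Koszul object on the classes $b_j^e$, which lies in $\thick(R\kos b)$.

For (ii), the group $H^*(M\kos a_1)$ is an extension of the kernel of $a_1$ on $H^*(M)$ by the cokernel of $a_1$. Induction on the length of $a$, together with the graded Nakayama lemma, gives both ``only if'' statements. Conversely, if $H^*(M)$ is finite over $k[a]$ then so is $H^*(M\kos a)$, and the latter is annihilated by each $a_i^2$.
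\end{proof}

A \emph{local system} on $B$ is a functor $\mm$ from $B$ to the derived $\infty$-category of $k$. Its derived sections form an $R$-module $\Gamma(\mm)$. We call $\mm$ \emph{nilpotent} if the cohomology of its stalk is bounded below, is finite-dimensional in each degree, and carries a nilpotent action of $\pi_1(B)$ in each degree. We call it \emph{finite} if in addition the stalk is finite-dimensional.

\begin{lmm}\label{locsys}
The functor $\Gamma$ is a symmetric monoidal equivalence from finite local systems to perfect $R$-modules. For every nilpotent local system $\mm$, the module $\Gamma(\mm)\otimes_Rk$ is the stalk of $\mm$.
\end{lmm}

\begin{proof}
Using Postnikov filtrations and composition series, we see that the finite local systems are the objects of $\thick(k)$, where $k$ is the constant system. Since $\Gamma(k)=\End(k)=R$, both assertions hold for finite systems. A nilpotent system is the colimit of its truncations $\tau^{\le n}\mm$, which are finite. The map $\Gamma(\tau^{\le n}\mm)\to\Gamma(\mm)$ is an isomorphism in degrees at most $n$, so $\Gamma$ preserves this colimit.
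\end{proof}

In particular $M\otimes_Rk\neq0$ for every nonzero perfect module $M$. Let now $F\to X\to B$ be a fibration such that each $H^i(F)$ is finite-dimensional with nilpotent monodromy. The cochains of the fibres form a nilpotent local system with sections $C^*(X)$. We recover the Eilenberg--Moore formula of \cite{Dw},
\begin{equation}\label{EM}
C^*(X)\otimes_Rk\simeq C^*(F).
\end{equation}
A sequence $\zeta$ in $H^*(X)$ acts on this local system, and the corresponding Koszul object is again nilpotent. Therefore
\begin{equation}\label{perfect}
C^*(F)\kos\zeta\ \text{ finite-dimensional}\quad\Longrightarrow\quad C^*(X)\kos\zeta\ \text{ perfect over }R.
\end{equation}

A space is \emph{$p$-finite} if it is connected and has finitely many nontrivial homotopy groups, all of which are finite $p$-groups. The following is the usual $p$-profinite approximation.

\begin{lmm}\label{profinite}
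For each connected space $B$ there is a cofiltered system of pointed $p$-finite spaces $K_\alpha$ under $B$ such that $C^*(B)\simeq\colim_\alpha C^*(K_\alpha)$.
\end{lmm}

\begin{proof}
Take all pointed maps from $B$ to $p$-finite spaces. This system is cofiltered, since the base component of a finite homotopy limit of $p$-finite spaces is $p$-finite. Every class in $H^n(B)$, $n\geq1$, comes from $K(\Z/p,n)$. If a class in $H^n(K_\alpha)$ vanishes on $B$, then $B$ lifts to the fibre of the corresponding map $K_\alpha\to K(\Z/p,n)$, and the class vanishes there.
\end{proof}

Let $\uu$ be the category of unstable modules over the Steenrod algebra. For $x$ of even degree let $P_0x$ be the top Steenrod power of $x$. In the cohomology of a space, $P_0x=x^p$. We use the following results of Carlsson, Miller, Lannes, Zarati and Schwartz; see \cite{La,LS,Sch}.

\begin{thm}\label{lannes}
Let $V$ range over the elementary abelian $p$-groups.
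\begin{enumerate}[(i)]
\item $H^*(BV)$ is injective in $\uu$.
\item If $K$ is $p$-finite, then the maps $f^*$, for $f\in[BV,K]$, form a basis of the vector space $\Hom_\uu(H^*(K),H^*(BV))$.
\item If $\Hom_\uu(N,H^*(BV))=0$ for all $V$, then each element of even degree in $N$ is annihilated by an iterate of $P_0$.
\end{enumerate}
\end{thm}

\section{Eilenberg--Mac Lane spaces}\label{SEM}

Throughout this section $A=K(\Z/p,n)$, with $n\geq1$. Recall that the Hopf algebra $H^*(A)$ is generated by primitive classes. Hence every class of positive degree has a power in the ideal generated by some sequence of primitive classes.

\begin{prop}\label{EMcase}
Let $T$ be a $C^*(A)$-algebra with $T\otimes_{C^*(A)}k=0$. Then $T\kos u=0$ for some sequence $u$ of primitive classes.
\end{prop}

\begin{proof}
Set $R=C^*(A)$, and let $\Lambda$ be the algebra of chains on $\Omega A$. Local systems on $A$ are the same as $\Lambda$-modules, which we grade homologically. By Lemma \ref{locsys} we identify the perfect $R$-modules with the $\Lambda$-modules in $\thick(k)$. We write $\otimes$ for their tensor product, which induces the tensor product of vector spaces on homology.

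By the work of Eilenberg--Mac Lane \cite{EML} and Cartan \cite{Ca}, $\Lambda$ is quasi-isomorphic, as a differential graded algebra, to a tensor product $\bigotimes_i\Lambda_i$ with zero differential. Each $\Lambda_i$ is either an exterior algebra or a truncated polynomial algebra of height $p$, on a generator $t_i$, and there are finitely many $t_i$ in each degree. (Indeed, $\Lambda$ is an iterated bar construction on $k[\Z/p]$, and the bar construction on each $\Lambda_i$ is multiplicatively quasi-isomorphic to an algebra of the same form.) We replace $\Lambda$ by this model. Let $C_N=\Lambda_1\otimes_k\dots\otimes_k\Lambda_N$, regarded as a quotient module of $\Lambda$. It is finite-dimensional, and so it lies in $\thick(k)$.

\textbf{Step 1.} \emph{If $\xi\colon J\to k$ is a map in $\thick(k)$ which is zero on homology, then $\xi^{\otimes m}\otimes C_N=0$ for some $m$ and $N$.}

Choose $c\geq0$ such that the dual $J^\vee$ has no homology above degree $c$. Choose $N$ such that $|t_i|>c$ for all $i>N$. Then the graded module $C_N$ has a free resolution over $\Lambda$ whose $s$-th term is concentrated in degrees at least $s(c+1)$. Let $\Omega^s$ be its $s$-th syzygy. A map out of $\Omega^s[s]$ which is zero on homology vanishes on the free module that covers it, and so it factors through $\Omega^{s+1}[s+1]$. Each map in the composite
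$$
C_N\longrightarrow C_N\otimes J^\vee\longrightarrow\dots\longrightarrow C_N\otimes(J^\vee)^{\otimes m},
$$
induced by $\xi^\vee$, is zero on homology. Thus the composite factors through $\Omega^m[m]$, which is concentrated in degrees at least $m(c+1)$. The target has no homology above degree $d+mc$, where $d$ is the top degree of $C_N$. Since $\Lambda$ is nonnegatively graded, the composite is null for $m>d$. By duality $\xi^{\otimes m}\otimes C_N=0$.

\textbf{Step 2.} \emph{For each $N$ there is a sequence $u$ of primitive classes such that $R\kos u\in\thick(C_N)$.}

The module $k$ has a periodic resolution over $\Lambda_i$. Let $y_i\in\Ext_\Lambda^*(k,k)=H^*(A)$ be the inflation of the periodicity class. Its cone $Z_i$ is inflated from a perfect $\Lambda_i$-module. Choose a sequence $u$ of primitive classes such that $y_1,\dots,y_N$ have powers in the ideal generated by $u$, and set $Y=R\kos u$. Then $y_1,\dots,y_N$ act nilpotently on $\Ext^*_\Lambda(k,Y)$.

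Declaring every $t_i$ to be primitive makes $\Lambda$ a cocommutative Hopf algebra. This gives a second tensor product $\boxtimes$ on $\Lambda$-modules, again with unit $k$. The module $Z=Z_1\boxtimes\dots\boxtimes Z_N$ is inflated from a perfect module over the algebra $C_N$, so $Z\in\thick(C_N)$.

The maps $y_i\boxtimes(-)$ are natural, and on $k$ they are given by $y_i$. Hence composition with $y_i\boxtimes Y$ agrees on $\Ext^*_\Lambda(k,Y)$ with the action of $y_i$, and it is nilpotent for $i\leq N$. Since $Y\in\thick(k)$, it is also nilpotent on $\Ext^*_\Lambda(Y,Y)$. That is, $y_i^e\boxtimes Y=0$ for some $e$ and all $i\leq N$. It follows that $Y$ is a retract of the $\boxtimes$-product of $Y$ with the cones of $y_1^e,\dots,y_N^e$. This product lies in $\thick(Z)$, again because $Y\in\thick(k)$.

\textbf{Step 3.} The $R$-module $k$ is the filtered colimit of the perfect modules $E$ through which the augmentation factors as $R\to E\to k$. Since $T\otimes_Rk=0$, the map $R\to T\otimes_RE$ is null for one such $E$. Let $\xi\colon J\to R$ be the fibre of $R\to E$. The map $k\to E\otimes_Rk$ is split injective, so $\xi$ is zero on stalks.

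The unit of $T$ lifts to $T\otimes_RJ$, and extending the lift $T$-linearly shows that $T\otimes\xi$ is a split epimorphism. Then so is $T\otimes\xi^{\otimes m}\otimes C_N$, for all $m$ and $N$. By Step 1 this map is zero for some $m$ and $N$, and thus $T\otimes_RC_N=0$. By Step 2, $T\kos u=0$.
\end{proof}

We need a version in which the base point of $A$ is replaced by the image of a loop map.

\begin{prop}\label{loopmap}
Let $G$ be a connected loop space with cohomology of finite type, and let $\delta\colon G\to A$ be a loop map. Let $S$ be a $C^*(A)$-algebra with $S\otimes_{C^*(A)}C^*(G)=0$. Then $S\kos y=0$ for some sequence $y$ of primitive classes such that $\delta^*y=0$.
\end{prop}

\begin{proof}
The diagonal $A\to A\times A$ is the fibre of the difference map $d\colon A\times A\to A$. Regard $S\otimes_kC^*(G)$ as an algebra over $C^*(A\times A)$, and then over $C^*(A)$ by means of $d$. By \eqref{EM},
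$$
\big(S\otimes_kC^*(G)\big)\otimes_{C^*(A),\,d^*}k\simeq S\otimes_{C^*(A)}C^*(G)=0 .
$$
Through $d^*$, a primitive class $v$ acts as $\bar v=v\otimes1-1\otimes\delta^*v$. By Proposition \ref{EMcase} there is a sequence $u$ of primitive classes such that
\begin{equation}\label{vanish}
\big(S\otimes_kC^*(G)\big)\kos\bar u=0 .
\end{equation}

Let $W$ be the graded vector space spanned by $u$. By Lemma \ref{koszul}(i), equation \eqref{vanish} is not affected if we replace terms of $u$ by their $p$-th powers, which are again primitive, or if we replace $u$ by a homogeneous basis of $W$. We may therefore assume that no two distinct degrees occurring in $W$ have a power of $p$ as their ratio. The kernels of the linear maps $v\mapsto(\delta^*v)^{p^j}$ on $W$ increase with $j$, and so they stabilize. After raising all terms to a further power of $p$, we may assume that for $v\in W$ the class $\delta^*v$ is nilpotent only when it is zero. Finally, we take $u=(y,z)$, where $y$ is a basis of the kernel of $\delta^*$ on $W$ and $z$ completes it to a basis of $W$.

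With these choices the classes $(\delta^*z_i)^{p^j}$, for all $i$ and all $j\geq0$, are linearly independent. Consider the map to $H^*(G)$ from a polynomial algebra $P$ on primitive generators, which sends the generators to the classes $\delta^*z_i$. It is a map of connected Hopf algebras, and it is injective on primitives. By \cite{MM} it is injective, and $H^*(G)\cong P\otimes_kQ$ as a $P$-module, for some $Q\neq0$.

Set $N=H^*(S\kos y)$. Since $\bar y=y\otimes1$, the left side of \eqref{vanish} is
$$
\big((S\kos y)\otimes_kC^*(G)\big)\kos\bar z .
$$
The classes $\bar z_i=z_i\otimes1-1\otimes\delta^*z_i$ form a regular sequence on $N\otimes_kP\otimes_kQ$, with quotient isomorphic to $N\otimes_kQ$. Thus \eqref{vanish} says that $N\otimes_kQ=0$, and hence $S\kos y=0$.
\end{proof}

\section{Algebras over the cochains of a space}\label{Snull}

Let $K$ be a $p$-finite space which is not contractible. Its top homotopy group contains a subgroup of order $p$ on which $\pi_1(K)$ acts trivially. Hence there is a principal fibration
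\begin{equation}\label{stage}
A=K(\Z/p,n)\stackrel{\iota}{\longrightarrow}K\longrightarrow K_1,
\end{equation}
where $K_1$ is $p$-finite and the product of the orders of its homotopy groups is smaller than that of $K$. The connecting map $\Omega K_1\to A$ is a loop map, as it is obtained by looping the classifying map of \eqref{stage}. Let $G$ be the identity component of $\Omega K_1$, and let $\delta\colon G\to A$ be the restriction of the connecting map. The composite $\iota\circ\delta$ is null.

\begin{lmm}\label{norm}
Let $y\in H^*(A)$ be a primitive class of positive even degree with $\delta^*y=0$. Then $y^{p^j}$ lies in the image of $\iota^*\colon H^*(K)\to H^*(A)$ for some $j$.
\end{lmm}

\begin{proof}
Let $D$ be the image of $\iota^*$. Let $U\subseteq H^*(A)$ consist of the classes $x$ such that $f^*x=f'^*x$ whenever $f,f'\colon BV\to A$ satisfy $\iota f\simeq\iota f'$, for any elementary abelian $p$-group $V$. Then $D\subseteq U$ are unstable modules.

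First we check that $y\in U$. Suppose that $\iota f\simeq\iota f'$. By the exact sequence of the fibration $\Map(BV,K)\to\Map(BV,K_1)$, the map $f'$ is the sum of $f$ and a composite $BV\to\Omega K_1\to A$. As $A$ is connected, we may translate the map to $\Omega K_1$ into the identity component. Thus $f'\simeq f+\delta g$ for some $g\colon BV\to G$. Since $y$ is primitive,
$$
f'^*y=f^*y+g^*\delta^*y=f^*y .
$$

Next let $\varphi\colon U\to H^*(BV)$ be a morphism in $\uu$ which vanishes on $D$. By Theorem \ref{lannes}(i) it extends to $H^*(A)$. By Theorem \ref{lannes}(ii) the extension has the form $\sum_f\lambda_ff^*$, with $f\in[BV,A]$ and $\lambda_f\in k$. Vanishing on $D$ means that $\sum_f\lambda_f(\iota f)^*=0$. Applying Theorem \ref{lannes}(ii) to $K$, we see that the $\lambda_f$ add up to zero over each fibre of $[BV,A]\to[BV,K]$. The restriction of $f^*$ to $U$ is constant on these fibres, so $\varphi=0$.

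Thus $\Hom_\uu(U/D,H^*(BV))=0$ for all $V$. By Theorem \ref{lannes}(iii), $y^{p^j}=P_0^jy$ lies in $D$ for some $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
Set $R=C^*(B)$. The proof has two steps.

\textbf{Step 1.} Suppose that $B=K$ is $p$-finite. We use induction on the product of the orders of the homotopy groups of $K$. If $K$ is contractible then $T=0$. Otherwise choose a fibration \eqref{stage}, and set $R_1=C^*(K_1)$. By \eqref{EM} we have $C^*(A)\simeq R\otimes_{R_1}k$. Consider the $C^*(A)$-algebra
$$
S=T\otimes_RC^*(A)\simeq T\otimes_{R_1}k .
$$
Since $\iota\circ\delta$ is null, the map $R\to C^*(G)$ factors through $k$, and
$$
S\otimes_{C^*(A)}C^*(G)\simeq(T\otimes_Rk)\otimes_kC^*(G)=0 .
$$
By Proposition \ref{loopmap}, $S\kos y=0$ for a sequence $y$ of primitive classes with $\delta^*y=0$. By Lemma \ref{norm} there is a sequence $b$ in $H^*(K)$ such that each $\iota^*b_i$ is a power of $y_i$. Lemma \ref{koszul}(i) then gives
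$$
(T\kos b)\otimes_{R_1}k\simeq S\kos\iota^*b=0 .
$$

Now let $T'=T\otimes_R\End_R(R\kos b)\simeq(T\kos b)\otimes_R(R\kos b)^\vee$. This is an $R$-algebra, and hence an $R_1$-algebra, and $T'\otimes_{R_1}k=0$. By induction, $T'\kos c=0$ for some sequence $c$ in $H^*(K_1)$, which we pull back to $K$. As $R\kos b$ is a retract of $\End_R(R\kos b)\otimes_RR\kos b$, we conclude that $T\kos(b,c)=0$.

\textbf{Step 2.} In general, write $R\simeq\colim_\alpha R_\alpha$ with $R_\alpha=C^*(K_\alpha)$, as in Lemma \ref{profinite}. Then
$$
0=T\otimes_Rk\simeq\colim_\alpha\,T\otimes_{R_\alpha}k
$$
is a filtered colimit of algebras. The unit must be null at some stage, so $T\otimes_{R_\alpha}k=0$ for some $\alpha$. By Step 1, $T\kos a=0$ for a sequence $a$ pulled back from $H^*(K_\alpha)$.
\end{proof}

\begin{prop}\label{thickkos}
Let $B$ be connected, and let $M$ be a nonzero perfect module over $R=C^*(B)$. Then $R\kos a\in\thick(M)$ for some sequence $a$ in $H^*(B)$.
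\end{prop}

\begin{proof}
Let $T$ be the finite localization of $R$ away from $M$; see \cite[Theorem 3.3.3]{HPS}. It is a commutative $R$-algebra, and a perfect module $Y$ satisfies $T\otimes_RY=0$ if and only if $Y\in\thick(M)$. In particular
$$
(T\otimes_Rk)\otimes_k(M\otimes_Rk)\simeq T\otimes_RM\otimes_Rk=0 .
$$
Since $M\otimes_Rk\neq0$, we have $T\otimes_Rk=0$. By Theorem \ref{ThmC}, $T\otimes_RR\kos a=0$ for some sequence $a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorD}]
If $H^*(B)$ is finite over $k[a]$, then $R\kos a$ is perfect, and it is nonzero and finite-dimensional by Lemma \ref{koszul}(ii). Conversely, let $M$ be nonzero, perfect and finite-dimensional. Every module in $\thick(M)$ is finite-dimensional, so by Proposition \ref{thickkos} some $R\kos a$ is finite-dimensional. By Lemma \ref{koszul}(ii), $H^*(B)$ is finite over $k[a]$.
\end{proof}

\section{Extensions and quotients}\label{Sext}

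The passage to the quotient in Theorem \ref{ThmA} is now immediate. For the passage to the extension we need one more lemma.

\begin{lmm}\label{loopnil}
Let $B$ be connected with $H^*(B)$ finitely generated, and set $R=C^*(B)$. Then every class of positive even degree in $H^*(k\otimes_Rk)$ is nilpotent.
\end{lmm}

\begin{proof}
By Lemma \ref{profinite} and \eqref{EM}, $H^*(k\otimes_Rk)=\colim_\alpha H^*(\Omega K_\alpha)$. The Eilenberg--Moore spectral sequence of the path fibration over $K_\alpha$ converges \cite{Dw}. It gives a natural exhaustive filtration $F_0\subseteq F_1\subseteq\dots$ of $H^*(\Omega K_\alpha)$, in which $F_s/F_{s-1}$ is a subquotient of $\Tor_s^{H^*(K_\alpha)}(k,k)$. Each $F_s$ is stable under the Steenrod operations \cite{Re}.

In the colimit we obtain a filtration of $H^*(k\otimes_Rk)$ with the same properties, whose quotients are subquotients of the groups $\Tor_s^{H^*(B)}(k,k)$. These groups are finite-dimensional because $H^*(B)$ is Noetherian, so each $F_s$ is finite-dimensional. If $x\in F_s$ has positive even degree, then $x^{p^j}=P_0^jx$ lies in $F_s$ for all $j$. Hence it vanishes for large $j$.
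\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Set $R=C^*(B)$.

\textbf{Step 1.} (ii) implies (i). Choose a sequence $\zeta$ in $H^*(X)$ such that $H^*(X)$ is finite over $k[\zeta]$. Then $H^*(F)$ is also finite over $k[\zeta]$. By Lemma \ref{koszul}(ii), the modules $C^*(X)\kos\zeta$ and $C^*(F)\kos\zeta$ are nonzero and finite-dimensional. By \eqref{perfect} the first is perfect over $R$, and Corollary \ref{CorD} applies.

\textbf{Step 2.} (i) implies (ii). Choose a sequence $w$ in $H^*(F)$ such that $H^*(F)$ is finite over $k[w]$. By \eqref{EM} there are equivalences of commutative algebras
$$
C^*(F)\otimes_{C^*(X)}k\simeq\big(k\otimes_RC^*(X)\big)\otimes_{C^*(X)}k\simeq k\otimes_Rk .
$$
By Lemma \ref{loopnil}, each $w_i$ becomes nilpotent in this algebra. Thus the $C^*(X)$-algebra $T_i=C^*(F)[w_i^{-1}]$ satisfies $T_i\otimes_{C^*(X)}k=0$. Apply Theorem \ref{ThmC} to the space $X$ and to each $T_i$, and join the resulting sequences. We obtain a sequence $\zeta$ in $H^*(X)$ such that
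$$
\big(C^*(F)\kos\zeta\big)[w_i^{-1}]=0\qquad\text{for all }i .
$$
The cohomology of $C^*(F)\kos\zeta$ is finite over $k[w]$, and we have just seen that it is annihilated by a power of each $w_i$. So it is finite-dimensional. By Lemma \ref{koszul}(ii), $H^*(F)$ is finite over $k[\zeta]$, and hence over $H^*(X)$.

By \eqref{perfect}, $C^*(X)\kos\zeta$ is a perfect $R$-module. Choose a sequence $a$ in $H^*(B)$ with $R\kos a$ finite-dimensional. Then $C^*(X)\kos(\zeta,a)$ lies in $\thick(R\kos a)$, so it is finite-dimensional too. By Lemma \ref{koszul}(ii), $H^*(X)$ is finite over $k[\zeta,a]$.
\end{proof}

The following standard consequence of the transfer allows us to deal with arbitrary monodromy.

\begin{lmm}\label{cover}
Let $Y'\to Y$ be a finite regular covering of connected spaces. If $H^*(Y')$ is finitely generated, then so is $H^*(Y)$.
\end{lmm}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup of the covering group. The algebra $H^*(BP)$ is finitely generated \cite{Ev,Ve}, and $P$ acts nilpotently on each $H^i(Y')$. By Theorem \ref{ThmA}, applied to $Y'\to Y'/P\to BP$, the algebra $H^*(Y'/P)$ is Noetherian. The transfer makes $H^*(Y)$ a direct summand of $H^*(Y'/P)$ as an $H^*(Y)$-module. Hence every homogeneous ideal of $H^*(Y)$ is contracted from $H^*(Y'/P)$, and $H^*(Y)$ is Noetherian.
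\end{proof}

\section{Extensions of partial groups}\label{Spartial}

Let $\M$ be a finite partial group. We first build its nerve out of finitely many classifying spaces of finite groups, and then follow the method of Venkov \cite{Ve} and Quillen \cite{Qu}. The filtration below is the one by symmetric skeleta; compare \cite{HM}.

The \emph{vertex set} of a simplex $[x_1|\dots|x_n]$ is the subset $\{1,\,x_1,\,x_1x_2,\,\dots,\,x_1\cdots x_n\}$ of $\M_1$. Subsets which arise in this way are called \emph{stars}. For a finite set $\sigma$, let $E\sigma$ be the contractible simplicial set whose $n$-simplices are all the tuples in $\sigma^{n+1}$. Let $\partial E\sigma$ consist of the tuples which omit some element of $\sigma$.

By a theorem of Hackney and Lynd \cite{HL}, the simplicial structure of $\M$ extends to a symmetric one. This means that for each star $\sigma$ there is a simplicial map
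$$
q_\sigma\colon E\sigma\longrightarrow\M,\qquad(g_0,\dots,g_n)\longmapsto[g_0^{-1}g_1|\dots|g_{n-1}^{-1}g_n].
$$
A bijection $\gamma$ between subsets of stars is a \emph{translation} if $\gamma(h)^{-1}\gamma(h')=h^{-1}h'$ for all $h$ and $h'$. If $\tau$ is a subset of a star and $g\in\tau$, then $h\mapsto g^{-1}h$ is a translation from $\tau$ onto a star. Let $H_\sigma$ be the group of translations from a star $\sigma$ to itself. By the cancellation rule it acts freely on $\sigma$. Thus $E\sigma/H_\sigma$ is a classifying space for $H_\sigma$, and $q_\sigma$ factors through it.

Let $\M^r\subseteq\M$ consist of the simplices whose vertex set has at most $r+1$ elements. Then $\M^0$ is a point, and $\M^r=\M$ for large $r$.

\begin{lmm}\label{cells}
The simplicial set $\M^r$ is obtained from $\M^{r-1}$ by attaching $E\sigma/H_\sigma$ along $\partial E\sigma/H_\sigma$, for one star $\sigma$ in each translation class of stars with $r+1$ elements. The pair $(E\sigma/H_\sigma,\partial E\sigma/H_\sigma)$ is equivalent to the Borel construction of $H_\sigma$ on $(\Delta^\sigma,\partial\Delta^\sigma)$, where $\Delta^\sigma$ is the affine simplex with vertex set $\sigma$.
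\end{lmm}

\begin{proof}
A simplex of $\M^r$ outside $\M^{r-1}$ is the image under $q_\sigma$ of a tuple which uses every element of $\sigma$, where $\sigma$ is any star in the translation class of its vertex set. Suppose that two such tuples $(g_i)$ and $(g_i')$, in stars $\sigma$ and $\sigma'$, have the same image. Then $g_i^{-1}g_j=g_i'^{-1}g_j'$ for all $i$ and $j$, so $g_i\mapsto g_i'$ is a translation from $\sigma$ to $\sigma'$. This proves the first assertion.

The affine map $|E\sigma|\to\Delta^\sigma$ is equivariant, and it restricts to an equivalence $|E\tau|\to\Delta^\tau$ for each $\tau\subseteq\sigma$. Hence it is an equivalence of pairs. Since $H_\sigma$ acts freely on $E\sigma$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmE}]
Fix an integer $N>0$ divisible by the orders of all the groups $H_\sigma$. For a group $H$ of order dividing $N$, let $c_i(H)\in H^{2i}(BH)$ be the $i$-th Chern class of the sum of $N/|H|$ copies of the regular representation. These classes are natural for monomorphisms.

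\textbf{Step 1.} \emph{For each $1\leq i\leq N$ there are a power $q$ of $p$ and a class $a_i\in H^*(\M)$ whose restriction to $E\sigma/H_\sigma$ is $c_i(H_\sigma)^q$, for every star $\sigma$.}

We construct the class over $\M^r$ by induction, starting with the zero class on $\M^0$. Suppose that $x\in H^*(\M^{r-1})$ has the required restrictions for all stars with at most $r$ elements. Let $\sigma$ be a star with $r+1$ elements, and consider the class $x-c_i(H_\sigma)^q$ on $\partial E\sigma/H_\sigma$.

Let $\tau$ be a proper nonempty subset of $\sigma$, with stabilizer $J\leq H_\sigma$. Choose a translation from $\tau$ onto a star $\tau'$. It embeds $J$ in $H_{\tau'}$, and the map $E\tau/J\to\M^{r-1}$ factors through $E\tau'/H_{\tau'}$. Thus $x$ restricts to $c_i(J)^q$ on $E\tau/J$, and so does $c_i(H_\sigma)^q$. By Lemma \ref{cells}, their difference is a class in the equivariant cohomology of the finite complex $\partial\Delta^\sigma$ which vanishes on every orbit. Filtering by the skeleta of the barycentric subdivision shows that such a class is nilpotent.

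After replacing $x$ by $x^{p^j}$ and $q$ by $qp^j$, for large $j$, the two classes agree on $\partial E\sigma/H_\sigma$ for all of the finitely many $\sigma$. By the Mayer--Vietoris sequence they are the restrictions of a single class on $\M^r$.

\textbf{Step 2.} Proof of (i). Set $a=(a_1,\dots,a_N)$. By Lemma \ref{cells} and the Thom isomorphism,
$$
H^*(\M^r,\M^{r-1};L)\cong\bigoplus_\sigma H^{*-r}(BH_\sigma;L\otimes\varepsilon_\sigma),
$$
where $\varepsilon_\sigma$ is the orientation character of $\Delta^\sigma$. The cohomology of a finite group with finite-dimensional coefficients is finite over the algebra generated by the Chern classes of a faithful representation \cite{Ve,Qu}. So each summand is finite over $k[a]$. The filtration is finite, and hence $H^*(\M;L)$ is finite over $k[a]$.

\textbf{Step 3.} Proof of (ii). The finitely generated algebra $H^*(F)$ has a finite group of graded automorphisms. Hence there is a connected finite regular covering $B'\to|\M|$ over which the monodromy is trivial. By Step 2, applied to a permutation module, $H^*(B')$ is finite over $k[a]$. By Theorem \ref{ThmA}, the pullback $X'$ of $X$ to $B'$ has finitely generated cohomology. By Lemma \ref{cover}, so has $X$.
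\end{proof}

\section{Applications}\label{Sapp}

\begin{proof}[Proof of Corollary \ref{CorB}]
Let $B'\to B$ be the finite regular covering associated to the kernel of the action of $\pi_1(B)$ on $H^*(F)$. The pullback $X'$ of $X$ is a finite covering of $X$, so its cohomology is finite-dimensional. The group $\pi_1(B')$ acts trivially on $H^0(F)$, and so it fixes each component of $F$. A choice of component gives a fibration of connected spaces $F_0\to X_0\to B'$, where $X_0$ is a component of $X'$. Its monodromy is trivial, and both $H^*(F_0)$ and $H^*(X_0)$ are finite-dimensional. By Theorem \ref{ThmA}, $H^*(B')$ is finitely generated. By Lemma \ref{cover}, so is $H^*(B)$.
\end{proof}

\begin{expl}
Let $F\to X\to B$ be a fibration in which $F$ and $X$ are classifying spaces of $p$-local finite or $p$-local compact groups, and $\pi_1(B)$ is a finite $p$-group. The cohomology of $F$ and of $X$ is finitely generated by \cite{BLO,BCHV}. Thus Theorem \ref{ThmA} says that the quotient $B$ has finitely generated cohomology exactly when $H^*(F)$ is finite over $H^*(X)$. No algebraic model for $B$ is required.
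\end{expl}

\begin{expl}
Let $X$ be a connected finite complex whose universal cover has the homotopy type of a finite complex. Applying Corollary \ref{CorB} to $\widetilde X\to X\to B\pi_1(X)$, we see that the group $\pi_1(X)$ has finitely generated mod $p$ cohomology for every $p$. It is not necessary to assume that this group is virtually torsion-free.

In the other direction, let $1\to N\to\Gamma\to Q\to1$ be an extension of discrete groups. Suppose that $N$, and all subgroups of finite index in $Q$, have finitely generated cohomology. Then so has $\Gamma$, by Theorem \ref{ThmA} and Lemma \ref{cover}.
\end{expl}

\begin{expl}\label{rational}
Corollary \ref{CorB} is false with rational coefficients, even for nilpotent monodromy. There are linear actions of vector groups, defined over $\Q$, whose rings of invariants are not finitely generated; see \cite{To}. Restricting such an action to a suitable lattice, we obtain a unipotent action of $\Gamma=\Z^n$ on a torus $\mathbb{T}$ such that $H^*(B\mathbb{T};\Q)^\Gamma$ is not finitely generated.

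Set $B=B(\mathbb{T}\rtimes\Gamma)$. There is a fibration $\mathbb{T}\to B\Gamma\to B$, whose fibre and total space are tori. Consider the rational Serre spectral sequence of $B\mathbb{T}\to B\to B\Gamma$. The squaring map of $\mathbb{T}$ acts on its row of degree $2j$ as multiplication by $2^j$, so the spectral sequence degenerates. Thus $H^*(B\mathbb{T};\Q)^\Gamma$ is a quotient of $H^*(B;\Q)$, and the latter is not finitely generated.
\end{expl}

\end{document}
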